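# Every skewed boundary layer is unstable: growing modes without structural conditions, and breakdown of the Prandtl expansion without forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu, Ma, Wu and Zhang constructed modes growing like $e^{ct/\sqrt\nu}$ for a class of three-dimensional boundary layer profiles. We prove that such modes exist whenever the two tangential components are linearly independent. This follows from a new criterion: every non-monotone profile on the half-line is Rayleigh unstable. We then prove nonlinear instability for the unforced Navier–Stokes equations. Perturbations of size $e^{-\lambda T/\sqrt\nu}$ produce a wall-normal velocity of order one at time $T$, even if the profile is not analytic.

## 1. Introduction

### 1.1 Setting

Consider

$$
\partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad \nabla\cdot u^\nu=0,\qquad u^\nu|_{z=0}=0, \tag{1.1}
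$$

with horizontal variable $\mathbf x\in\mathbb R^2$ and $z>0$. A *profile* is a map $\mathbf U=(U_1,U_2):[0,\infty)\to\mathbb R^2$ such that, for some $\gamma\in(0,1]$,

$$
\mathbf U\in C^{1,\gamma}_{\rm loc}([0,\infty)),\qquad \mathbf U(0)=0,\qquad \mathbf U(Z)\to\mathbf U_\infty,\quad \mathbf U'(Z)\to0\quad (Z\to\infty).
$$

Scalar profiles are defined in the same way. We call $\mathbf U$ *skewed* if $U_1$ and $U_2$ are linearly independent functions.

Write a wave vector as $\xi=\alpha e$, with $\alpha>0$ and $|e|=1$, and put $U=e\cdot\mathbf U$. A number $c$ with $\operatorname{Im}c>0$ is an *unstable Rayleigh eigenvalue* at $\xi$ if

$$
\big((U-c)\psi'-U'\psi\big)'=\alpha^2(U-c)\psi \tag{1.2}
$$

has a solution $0\ne\psi\in H^1_0(\mathbb R_+)$. Let $\Lambda(\xi)$ be the supremum of $\alpha\operatorname{Im}c$ over these eigenvalues, or $0$ if there are none. Put $\Lambda_*=\sup_\xi\Lambda(\xi)$.

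A *viscous mode* is a solution of the Navier–Stokes equations linearized at $(\mathbf U(z/\sqrt\nu),0)$ that has the form

$$
e^{i(\xi\cdot\mathbf x-\alpha ct)/\sqrt\nu}\,\tilde u(z/\sqrt\nu),\qquad 0\ne\tilde u\in H^2\cap H^1_0(\mathbb R_+).
$$

Finally, let $\mathbf U^t$ solve the heat equation on $\mathbb R_+$ with zero boundary value and $\mathbf U^0=\mathbf U$. Then

$$
\bar u^\nu(t)=(\mathbf U^t(z/\sqrt\nu),0)
$$

solves (1.1) and equals its own Prandtl expansion.

### 1.2 Previously known results

**Linear theory.** Crossflow instability has been studied in physics since Gregory, Stuart and Walker [6]. Liu, Wang and Yang [11] proved an instability of this type for the three-dimensional Prandtl equations.

For Navier–Stokes, the best result I know is that of Liu, Ma, Wu and Zhang [10]. They construct a viscous mode with $\operatorname{Im}c$ bounded below as $\nu\to0$, under these assumptions:

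- $\mathbf U$ is $C^4$ and converges exponentially;
- $U_1'(0)>0$, and $U_1>0$ on $(0,\infty)$;
- $U_1''(0)U_2'(0)\ne U_2''(0)U_1'(0)$;
- $\|U_2/U_1\|_\infty$ satisfies an explicit upper bound in terms of the derivatives at the wall.

The third assumption fails for every unforced layer $\mathbf U^t$ with $t>0$, because $\partial_Z^2\mathbf U^t(0)=0$. The classical sufficient conditions for Rayleigh instability, such as those in [2, 9], require monotonicity or a special structure of the inflection values.

**Nonlinear theory.** In two dimensions, Grenier [7] proved an instability of size $\nu^{1/4}$ in $L^\infty$. Grenier and Nguyen [8] reached size one for analytic profiles with a simple unstable eigenvalue. Bian and Grenier [3] obtain size one for holomorphic Rayleigh-unstable profiles, and size $\nu^\theta$, for any $\theta>0$, for smooth ones. These theorems of [3, 8] use initial perturbations of size $\nu^N$ **and an external force** of size $\nu^N$. The instability occurs at times $O(\sqrt\nu\log\frac1\nu)$.

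### 1.3 New results

**Theorem A.** *Let $U$ be a scalar profile with $U'(Z_0)=0$ and $U(Z_0)\ne U_\infty$ for some $Z_0\ge0$. Then (1.2) has unstable eigenvalues $c_n\to U(Z_0)$ at wave numbers $\alpha_n\to0$. In particular, every non-monotone scalar profile is Rayleigh unstable.*

**Theorem B.** *Let $\mathbf U$ be a profile.*

1. *If $\mathbf U$ is skewed and $e\perp\mathbf U_\infty$ is a unit vector, then $\Lambda(\alpha e)>0$ for some arbitrarily small values of $\alpha$.*
2. *If $c$ is an unstable Rayleigh eigenvalue at $\xi$, then for all small $\nu$ there is a viscous mode with wave vector $\xi$ and speed $c_\nu$, and $c_\nu\to c$.*
3. *Conversely, if viscous modes with fixed $\xi$ and $\inf\operatorname{Im}c_\nu>0$ exist along a sequence $\nu\to0$, then $\Lambda(\xi)>0$.*

Thus **every skewed profile has a mode with growth rate of order $\nu^{-1/2}$**. The four assumptions of [10] are replaced by linear independence, which they imply. Independence cannot be dropped: for $\mathbf U=(1-e^{-Z})\mathbf U_\infty$, Rayleigh's inflection point theorem gives $\Lambda_*=0$.

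The main new part of Theorem B is (1). Versions of (2) under stronger hypotheses appear in [8, 10]. The modes in (1) lie on a different branch from those of [10].

For the nonlinear theorem put $r(t)=\sqrt t$. If $\mathbf U'$ has a bounded holomorphic extension to $\{x+iy:|y|<\theta_*\min(x,1)\}$ for some $\theta_*>0$, one may instead take $r(t)\equiv1$. We call this the *analytic case*.

**Theorem C.** *Let $\mathbf U$ be a profile with $\Lambda_*>0$, for example any skewed profile, and let $0<\lambda<\Lambda_*$. There are constants $c_1,C,T_0,\nu_0>0$, a vector $\xi_*\ne0$, and a function $\Psi(Z)$ equal to $Z^2e^{-Z}$ times a polynomial, with the following property.*

*For $\nu\le\nu_0$ and $C\sqrt\nu\le T\le T_0$, the unforced system (1.1) on $\mathbb T^2\times\mathbb R_+$ has a global solution, smooth for $t>0$, with*

$$
u^\nu(0)=\bar u^\nu(0)+\eta\operatorname{Re}\Big[e^{i\mathbf n\cdot\mathbf x}\Big(\tfrac{\mathbf n}{|\mathbf n|}\Psi',\,-i\sqrt\nu|\mathbf n|\Psi\Big)\big(\tfrac z{\sqrt\nu}\big)\Big], \tag{1.3}
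$$

*where $\mathbf n\in\mathbb Z^2$, $|\mathbf n-\xi_*/\sqrt\nu|\le1$ and $0<\eta\le Ce^{-\lambda T/\sqrt\nu}$. Its wall-normal component satisfies*

$$
\|u^\nu_3(T)\|_{L^p}\ge c_1\,r(T)\,\nu^{1/(2p)}\qquad(1\le p\le\infty). \tag{1.4}
$$

Since $\bar u_3^\nu=0$, this has the following consequences.

**(a) The Prandtl expansion fails for perturbations small in any Gevrey class.** Fix $T\le T_0$. Then $\|u^\nu(T)-\bar u^\nu(T)\|_\infty\ge c_1\sqrt T$ for all small $\nu$. The initial perturbation $v_0$ satisfies $\|\partial^av_0\|_{L^2\cap L^\infty}\le C\eta(C/\sqrt\nu)^{|a|}$ for every multi-index $a$. Hence

$$
\sum_a\frac{\varrho^{|a|}}{(a!)^s}\|\partial^av_0\|_{L^2\cap L^\infty}\le C\exp\Big(C_s(\varrho/\sqrt\nu)^{1/s}-\lambda T/\sqrt\nu\Big).
$$

This tends to zero for every $s>1$ and $\varrho>0$. It also does so for $s=1$ if $\varrho$ is a small multiple of $T$. This proves, for the nonlinear equations, the failure predicted in [10]. It contrasts with the Gevrey stability of concave two-dimensional layers [5].

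**(b) The order $T/\sqrt\nu$ of the exponent is optimal.** By the energy inequality, the $L^2$ norm of any perturbation grows by at most the factor $\exp(\|\mathbf U'\|_\infty T/(2\sqrt\nu))$.

**(c) The force in the theorem of Grenier and Nguyen is unnecessary.** In the analytic case, take $T=N\sqrt\nu\log\frac1\nu$ with $N$ large. If $U_2=0$, one may take $\xi_*$ and $\mathbf n$ along the first axis, and the solution is then two-dimensional.

For non-analytic profiles, we reach size one at a fixed, arbitrarily small time, rather than at a time tending to zero. We make no claim about failure of the inviscid limit in $L^2$.

**Sources of ideas.** Long-wave expansions of Rayleigh's equation go back to Drazin and Howard [4]. We combine that viewpoint with a rescaling argument and Hopf's lemma, so that no nondegeneracy is needed. The unknown $q$ in Section 3 comes from Ukai's Stokes formula [13]. The combination of strong convergence and compactness follows Vishik's spectral argument, as used in [1]. The series in Section 6 is Grenier's [7], and summing it in analytic norms is the idea of [8]. Our complex domains are time-dependent versions of those in [12].

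## 2. Proof of Theorem A

**Lemma 2.1.** *Let $\mu\ne0$ be a positive measure on $\mathbb R$ with $\mu([-t,t])\le Ct^p$ for $t\ge1$, where $0<p<1$. Then*

$$
g(\zeta)=\int\frac{d\mu(t)}{(t-\zeta)^2}
$$

*is nonconstant and takes a negative real value in the upper half-plane.*

*Proof.* The function $f(\zeta)=\int(t-\zeta)^{-1}d\mu(t)$ is holomorphic in the upper half-plane. Its imaginary part $h$ is positive and harmonic, and

$$
g=f'=\partial_yh+i\partial_xh .
$$

For $y\ge1$ we have $h(x+iy)\le H(x):=\int|t-x-i|^{-1}d\mu(t)$. Splitting the integrals at $|t|=4M$ gives, for $M\ge2$,

$$
\int_M^{2M}H(\pm x)\,dx\le CM^p\log M,\qquad \sup_{|x|\le2M}h(x+iM)\le CM^{p-1}.
$$

Hence there are $x_\pm\in\pm[M,2M]$ with $H(x_\pm)\le CM^{p-1}\log M$.

For large $M$ it follows that $h<h(i)$ on the top and the vertical sides of $[x_-,x_+]\times[1,M]$. The maximum of $h$ on this rectangle is therefore attained at a point $\zeta_0$ of the open bottom side. There $\partial_xh=0$, and Hopf's lemma gives $\partial_yh<0$. So $g(\zeta_0)<0$. Since $g(iy)\to0$ as $y\to\infty$, the function $g$ is nonconstant. ∎

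Put $c_0=U(Z_0)$ and $b=(U_\infty-c_0)^2>0$. Choose $R>Z_0$ so that $\operatorname{Re}(U-c)^2\ge b/4$ on $[R,\infty)$ for all $c$ close to $c_0$.

**Step 1: choice of scales.** Let

$$
N(\rho)=|\{Z\in[0,R]:|U(Z)-c_0|\le\rho\}|.
$$

Then $N\le R$. Since $U'(Z_0)=0$, we also have $N(\rho)\ge C^{-1}\rho^{1/(1+\gamma)}$ for small $\rho$. Fix $p\in(\frac1{1+\gamma},1)$ and choose $\rho_n\ge1/n$ with

$$
N(\rho_n)\rho_n^{-p}\ge\tfrac12\sup_{\rho\ge1/n}N(\rho)\rho^{-p}.
$$

The right side tends to infinity, so $\rho_n\to0$ and $\rho_n^2/N(\rho_n)\to0$.

Let $\mu_n$ be the image of $N(\rho_n)^{-1}dZ|_{[0,R]}$ under $(U-c_0)/\rho_n$. Then

$$
\mu_n([-1,1])=1,\qquad \mu_n([-t,t])\le2t^p\quad(t\ge1).
$$

A subsequence converges vaguely to a measure $\mu$ satisfying the hypotheses of Lemma 2.1. Let $\zeta_0$ be a point with $g(\zeta_0)<0$, and set

$$
\alpha=\alpha_n=\frac{\rho_n^2}{b\,|g(\zeta_0)|\,N(\rho_n)}\to0,\qquad c=c_0+\rho_n\zeta,\qquad a=(U-c)^2 .
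$$

Here $\zeta$ ranges over a closed disc in the upper half-plane centred at $\zeta_0$. Vague convergence and the uniform growth bound on $\mu_n$ give, uniformly on this disc,

$$
b\alpha\int_0^R\frac{dZ}{a}\to-\frac{g(\zeta)}{g(\zeta_0)},\qquad \alpha\int_0^R\frac{dZ}{|a|}\le C. \tag{2.1}
$$

With $\psi=(U-c)F$, equation (1.2) becomes $(aF')'=\alpha^2aF$.

**Step 2: the interval $[0,R]$.** Solve

$$
F'=\alpha G/a,\qquad G'=\alpha aF,\qquad F(0)=0,\quad G(0)=1.
$$

By (2.1), $\|F\|_\infty\le C\|G\|_\infty$. Also $\|G-1\|_\infty\le C\alpha\|F\|_\infty$. Therefore

$$
G=1+O(\alpha),\qquad F(R)=\alpha\int_0^Ra^{-1}dZ+O(\alpha). \tag{2.2}
$$

**Step 3: the interval $[R,\infty)$.** Put $\tilde a(s)=a(R+s/\alpha)$. This function is uniformly bounded, and $\operatorname{Re}\tilde a\ge b/4$. By Lax–Milgram there is a unique $E\in H^1(\mathbb R_+)$ with

$$
(\tilde aE')'=\tilde aE,\qquad E(0)=1.
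$$

It is holomorphic in $\zeta$ and uniformly bounded in $H^1$. Testing against $e^{-s}$ gives

$$
m:=-(\tilde aE')(0)=\int_0^\infty\tilde a\,(E-E')e^{-s}ds .
$$

Since $\int_0^\infty(E-E')e^{-s}ds=1$, dominated convergence yields

$$
|m-b|\le C\|(\tilde a-b)e^{-s}\|_{L^2}\to0, \tag{2.3}
$$

uniformly in $\zeta$.

**Step 4: matching.** Extend $F$ by $F(R)E(\alpha(Z-R))$ for $Z>R$. The result is a nonzero $H^1_0$ solution provided that

$$
\mathcal D_n(\zeta):=G(R)+mF(R)=0.
$$

By (2.1)–(2.3), the holomorphic functions $\mathcal D_n$ converge uniformly to $1-g(\zeta)/g(\zeta_0)$. This limit is nonconstant and vanishes at $\zeta_0$. Hurwitz's theorem gives zeros $\zeta_n\to\zeta_0$. The numbers $c_n=c_0+\rho_n\zeta_n$ are the required eigenvalues.

For the last assertion, suppose that no point $Z_0$ as in the theorem exists. If $U(Z_1)=U_\infty$, then $U\equiv U_\infty$ on $[Z_1,\infty)$, since otherwise $|U-U_\infty|$ would have a positive interior maximum there. Before the first such point, or everywhere if there is none, $U'$ does not vanish. So $U$ is monotone. ∎

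## 3. A scalar equation, and the proof of Theorem B

### 3.1 The reduction

Fix $\xi=\alpha e$ and put

$$
\epsilon=\sqrt\nu,\qquad \tau=t/\epsilon,\qquad X=e\cdot\mathbf x/\epsilon,\qquad Z=z/\epsilon .
$$

Consider perturbations $(ue+ve^\perp,w)$ depending only on $(\tau,X,Z)$. With $\mathbf v=(u,w)$, their equations are

$$
\partial_\tau\mathbf v+U\partial_X\mathbf v+(U'w,0)+\nabla p-\epsilon\Delta\mathbf v=-\mathbf F,\qquad\nabla\cdot\mathbf v=0, \tag{3.1}
$$

$$
\partial_\tau v+U\partial_Xv+\mathbf v\cdot\nabla v-\epsilon\Delta v=-w\,e^\perp\!\cdot\mathbf U', \tag{3.2}
$$

with zero boundary values. For the nonlinear problem, $\mathbf F=\mathbf v\cdot\nabla\mathbf v$ and the profile is $\mathbf U^{\epsilon\tau}$. For viscous modes, the profile is frozen and the quadratic terms are omitted.

For a Fourier mode $e^{ikX}$ put $\kappa=|k|$ and

$$
I^+f(Z)=\kappa\int_0^Ze^{-\kappa(Z-y)}f(y)\,dy,\qquad I^-f(Z)=\kappa\int_0^\infty e^{-\kappa y}f(Z+y)\,dy.
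$$

These operators are contractions on $L^2(\mathbb R_+)$, and they depend continuously in norm on $\kappa>0$. For $k=0$ we set $I^\pm=0$. Define

$$
\begin{aligned}
\mathcal V_kq&=\big(q-I^+q,\ -i\operatorname{sgn}(k)I^+q\big),\\
\Pi_k\mathbf F&=F_1-I^-\big(F_1-i\operatorname{sgn}(k)F_2\big),\\
K_kq&=i\operatorname{sgn}(k)(2I^--1)(U'I^+q).
\end{aligned}
$$

**Lemma 3.1.** *If $q(\tau,Z)$ solves*

$$
\partial_\tau q+ikUq+K_kq-\epsilon(\partial_Z^2-k^2)q=-\Pi_k\mathbf F,\qquad q|_{Z=0}=0, \tag{3.3}
$$

*then $e^{ikX}\mathcal V_kq$ satisfies the no-slip condition and solves (3.1), in distributions, with right side $-e^{ikX}\mathbf F$.*

*Proof.* For $k=0$, (3.3) is the first component of (3.1), and the second component defines the pressure.

For $k\ne0$ put $\psi=I^+q/\kappa$. Then $\psi(0)=0$, $\psi'+\kappa\psi=q$ and $\mathcal V_kq=(\psi',-ik\psi)$. This field is divergence free and vanishes at the wall. Using $(\partial_Z-\kappa)I^-=-\kappa$, one computes

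$$
\begin{aligned}
(\partial_Z-\kappa)q&=\psi''-k^2\psi,\\
(\partial_Z-\kappa)(ikUq+K_kq)&=ik\big[(U\psi'-U'\psi)'-k^2U\psi\big],\\
(\partial_Z-\kappa)\Pi_k\mathbf F&=F_1'-ikF_2 .
\end{aligned} \tag{3.4}
$$

So applying $\partial_Z-\kappa$ to (3.3) gives exactly the curl of (3.1). A curl-free mode with $k\ne0$ is a gradient. ∎

For the frozen profile, define the bounded operator

$$
A_\xi=-i\alpha U-K_\alpha\qquad\text{on }L^2(\mathbb R_+).
$$

The map $\partial_Z+\alpha:H^1_0\to L^2$ is an isomorphism, and $\partial_Z-\alpha$ is injective on $L^2$. By (3.4), the equation $A_\xi q=-i\alpha cq$ is therefore equivalent to (1.2).

The operator $K_\alpha$ is compact, because $I^+$ maps $L^2$ boundedly into $H^1$ and $U'\to0$. By the analytic Fredholm theorem, the spectrum of $A_\xi$ in the open right half-plane consists of isolated eigenvalues of finite algebraic multiplicity. In particular,

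$$
\sigma(A_\xi)\subset\{\operatorname{Re}\zeta\le\Lambda(\xi)\},\qquad \Lambda_*\le3\|\mathbf U'\|_\infty. \tag{3.5}
$$

### 3.2 Proof of Theorem B

(1) The function $U=e\cdot\mathbf U$ vanishes at $0$ and at infinity. It is not identically zero, because $\mathbf U$ is skewed. So it is not monotone, and Theorem A applies.

(2) For $\operatorname{Re}\zeta>0$ let

$$
\mathcal R^\epsilon(\zeta)=\big(\zeta+i\alpha U-\epsilon(\partial_Z^2-\alpha^2)\big)^{-1},
$$

with the Dirichlet condition when $\epsilon>0$. The energy identity gives $\|\mathcal R^\epsilon(\zeta)\|\le1/\operatorname{Re}\zeta$.

If $f=(\zeta+i\alpha U)\varphi$ with $\varphi\in C_c^\infty(0,\infty)$, then

$$
\mathcal R^\epsilon f-\varphi=\epsilon\mathcal R^\epsilon(\varphi''-\alpha^2\varphi)\to0.
$$

Such $f$ are dense, so $\mathcal R^\epsilon\to\mathcal R^0$ strongly. Since $K_\alpha$ is compact,

$$
\mathcal T^\epsilon(\zeta):=1+\mathcal R^\epsilon(\zeta)K_\alpha\to\mathcal T^0(\zeta)\quad\text{in norm}. \tag{3.6}
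$$

By equicontinuity, the convergence is locally uniform in $\zeta$.

Let $\zeta_0=-i\alpha c$, and take $q_0\ne0$ with $\mathcal T^0(\zeta_0)q_0=0$. Consider an arbitrarily small closed disc about $\zeta_0$ on whose boundary $\mathcal T^0$ is invertible. For small $\epsilon$, the inverses $(\mathcal T^\epsilon)^{-1}$ are uniformly bounded on that boundary.

If $\mathcal T^\epsilon$ were invertible throughout the disc, the maximum principle would give the same bound at $\zeta_0$. This is impossible for small $\epsilon$, since $\mathcal T^\epsilon(\zeta_0)q_0\to0$. By the Fredholm alternative, $\mathcal T^\epsilon(\zeta_\epsilon)q=0$ for some $\zeta_\epsilon$ in the disc and some $q\ne0$.

Then $q\in H^2\cap H^1_0$, and $e^{\zeta_\epsilon\tau}q$ solves (3.3) with $\mathbf F=0$. Set

$$
(u,w)=\mathcal V_\alpha q,\qquad v=-\mathcal R^\epsilon(\zeta_\epsilon)(w\,e^\perp\!\cdot\mathbf U').
$$

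This is a viscous mode with speed $c_\nu=i\zeta_\epsilon/\alpha$.

(3) A growing viscous mode has $w\ne0$. Otherwise $u=0$ by incompressibility, and $v=0$ because $\mathcal R^\epsilon$ exists.

Put $\psi=iw/\alpha$ and $q=\psi'+\alpha\psi$. By (3.4), $\mathcal T^\epsilon(\zeta_\epsilon)q=0$ with $\zeta_\epsilon=-i\alpha c_\nu$. Taking the inner product of the eigenvalue equation with $q$ shows that $\zeta_\epsilon$ is bounded. By (3.6), $\mathcal T^0$ is not invertible at any limit point of $\zeta_\epsilon$. Hence $\Lambda(\xi)>0$. ∎

## 4. The time-dependent linear problem in $L^2$

The rest of the paper proves Theorem C. We may assume $\lambda>\Lambda_*/2$. Fix $\omega$ and $\xi_*$ with

$$
\tfrac12\Lambda_*<\omega<\lambda<\Lambda(\xi_*),
$$

and put $\alpha_*=|\xi_*|$. We always assume

$$
\epsilon\le\rho,\qquad|\xi-\xi_*|\le\rho,\qquad0\le s\le\tau\le\rho/\epsilon .
$$

The number $\rho\le\min(1,\alpha_*/2)$ will be decreased finitely many times. Constants are independent of $\epsilon$, $\xi$ and the times.

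From now on $U=e\cdot\mathbf U^{\epsilon\tau}$. The derivative $\partial_Z\mathbf U^t$ is the Neumann heat evolution of $\mathbf U'$, which is continuous and vanishes at infinity. Hence $\mathbf U^t\to\mathbf U$ in $W^{1,\infty}$ as $t\to0$. Also $\partial_Z\mathbf U^t(Z)\to0$ as $Z\to\infty$, uniformly for $t\le1$.

For $j\in\mathbb Z$, let $S_j(\tau,s)$ be the propagator of (3.3) with $k=j\alpha$ and $\mathbf F=0$. Let $G_j(\tau,s)$ be the propagator with $K_k$ omitted. On $L^2$,

$$
\|G_j(\tau,s)\|\le1,\qquad\|S_j(\tau,s)\|\le e^{3\|\mathbf U'\|_\infty(\tau-s)}. \tag{4.1}
$$

All unmarked norms in this section are $L^2$ norms or the associated operator norms.

**Lemma 4.1.** *Fix $j\ne0$ and $L>0$. If $\rho$ is small, then*

$$
\|S_j(s+\ell,s)-e^{\ell A_{j\xi_*}}\|\le3\qquad(0\le\ell\le2L).
$$

The error is not small. It is enough that its bound does not depend on $L$.

*Proof.* Write $A_{j\xi_*}=-iV-K$, with $V$ real and $K$ compact. Put

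$$
S^\epsilon(\ell)=e^{\ell(\epsilon\partial_Z^2-iV-K)},\qquad G^\epsilon(\ell)=e^{\ell(\epsilon\partial_Z^2-iV)} .
$$

The generators of $S_j$ and $S^\epsilon$ differ by a bounded operator whose norm is $o(1)$ as $\rho\to0$. So $S_j(s+\ell,s)=S^\epsilon(\ell)+o(1)$ in norm.

By the Trotter–Kato theorem, $G^\epsilon(\ell)\to G^0(\ell)$ and $S^\epsilon(\ell)^*\to S^0(\ell)^*$ strongly, uniformly for $\ell\le2L$. Since $K$ is compact,

$$
S^\epsilon(\ell)-G^\epsilon(\ell)=-\int_0^\ell G^\epsilon(\ell-\sigma)KS^\epsilon(\sigma)\,d\sigma
$$

converges in norm to $S^0(\ell)-G^0(\ell)$, uniformly for $\ell\le2L$. Finally, $\|G^\epsilon(\ell)-G^0(\ell)\|\le2$. ∎

**Lemma 4.2.** *Fix $J$. If $\rho$ is small, then $\|S_j(\tau,s)\|\le C_Je^{2\omega(\tau-s)}$ for $1\le|j|\le J$.*

*Proof.* We have $2\omega>\Lambda_*$. By (3.5) and the spectral radius formula, there is $L$ with $\|e^{LA_{j\xi_*}}\|+3\le e^{2\omega L}$ for all these $j$. Iterate Lemma 4.1, and use (4.1) on the last interval. ∎

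**Lemma 4.3.** *There are $\Psi$ as in Theorem C and constants $L,R,c_2,C>0$ with the following property. If $\rho$ is small and $L\le\tau_*\le\rho/\epsilon$, then $\phi(\tau)=S_1(\tau,0)(\Psi'+\alpha\Psi)$ satisfies $\|\phi(0)\|\ge c_2$ and*

$$
\|\phi(\tau)\|\le Ce^{-\lambda(\tau_*-\tau)}\|\phi(\tau_*)\|\qquad(0\le\tau\le\tau_*), \tag{4.2}
$$

$$
\|I^+\phi(\tau_*)\|_{L^1(0,R)}\ge c_2\|\phi(\tau_*)\|. \tag{4.3}
$$

*Proof.* Let $A=A_{\xi_*}$. Choose $\lambda_1\in(\lambda,\Lambda(\xi_*))$ so that $A$ has no spectrum on the line $\operatorname{Re}\zeta=\lambda_1$. Let $P$ be the Riesz projection for the spectrum to the right of that line, and put $Q=1-P$. The rank of $P$ is finite and nonzero.

Choose $L$ so large that, for $\ell\ge L$ and $M=e^{\lambda_1\ell}$,

$$
\|e^{\ell A}Pf\|\ge2M\|Pf\|,\qquad\|e^{\ell A}Qf\|\le\tfrac M2\|Qf\|,\qquad M\ge12(\|P\|+\|Q\|).
$$

Let $\mathcal C=\{f:\|Qf\|\le\|Pf\|\}$. On this cone, $\|f\|\le2\|Pf\|$. For $f\in\mathcal C$, $\ell\in[L,2L]$ and $S=S_1(s+\ell,s)$, Lemma 4.1 gives

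$$
\|PSf\|\ge M\|Pf\|\ge\|QSf\|. \tag{4.4}
$$

The functions $(\partial_Z+\alpha_*)(Z^ne^{-Z})$, $n\ge2$, span a dense subspace of $L^2$. Indeed, suppose that $f$ annihilates them, and let $\hat f$ be its Laplace transform. All derivatives of order at least two of $(\alpha_*-\zeta)\hat f(\zeta)$ vanish at $\zeta=1$. This function is therefore affine, and it vanishes at $\alpha_*$. So $\hat f$ is constant, which forces $f=0$.

We can thus choose $\Psi$ so that $f=\Psi'+\alpha_*\Psi$ satisfies $\|Qf\|<\|Pf\|$. For small $\rho$, the vector $\phi(0)$ lies in $\mathcal C$ and its norm is bounded below.

Divide $[0,\tau_*]$ into intervals with lengths in $[L,2L]$. By (4.4), $\phi$ lies in $\mathcal C$ at every endpoint. Over an interval of length $\ell$, the norm $\|P\phi\|$ grows by at least the factor $e^{\lambda\ell}$. Together with (4.1), this proves (4.2).

It remains to find $R$ and $c_2$ with $\|I^+f\|_{L^1(0,R)}\ge c_2\|f\|$ on $\mathcal C$. By continuity in $\kappa$, it suffices to take $\kappa=\alpha_*$. If the bound failed, there would be unit vectors $f_n\in\mathcal C$ with $\|I^+f_n\|_{L^1(0,n)}\le1/n$. Any weak limit $f$ would satisfy $I^+f=0$, so $f=0$. But $P$ has finite rank and $\|Pf_n\|\ge1/2$, a contradiction. ∎

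## 5. Linear estimates in complex domains

Write $r_\tau=r(\epsilon\tau)$. For either choice of $r$,

$$
r_\tau\le1,\qquad0\le r_\tau-r_s\le\sqrt{\epsilon(\tau-s)} .
$$

Let $\theta_1=1/4$, or $\theta_1=\min(1/4,\theta_*)$ in the analytic case. Let $\beta=\min(1/2,\alpha_*/4)$. For $0<\theta\le\theta_1$ define

$$
D_\theta(\tau)=\{Z=x+iy:\ |y|<\theta\min(x,r_\tau)\},\qquad\|f\|_{\theta,\tau}=\sup_{D_\theta(\tau)}e^{\beta x}|f|,
$$

for $f$ holomorphic in $D_\theta(\tau)$. If $r_\tau=0$, we use the weighted supremum on $(0,\infty)$ and require no holomorphy.

These norms control the $L^2(\mathbb R_+)$ norm. The time integrals below are taken pointwise in $Z$. They converge absolutely in these norms, so they preserve holomorphy. All constants are uniform in $\theta$.

Let $\theta<\theta'\le\theta_1$ and $Z\in D_\theta(\tau)$. The disc about $Z$ of radius $\frac12(\theta'-\theta)\min(x,r_\tau)$ lies in $D_{\theta'}(\tau)$. Cauchy's estimate gives

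$$
|f'(Z)|\le\frac{Ce^{-\beta x}\|f\|_{\theta',\tau}}{(\theta'-\theta)\min(x,r_\tau)}. \tag{5.1}
$$

**Lemma 5.1.** *Let $E_h$ be the Dirichlet or Neumann heat semigroup on $\mathbb R_+$, and let $h=\epsilon(\tau-s)>0$. There is an absolute constant $C_0\ge1$ with*

$$
\|E_hf\|_{\theta,\tau}+\sqrt h\,\|\partial_ZE_hf\|_{\theta,\tau}\le C_0\|f\|_{\theta,s}.
$$

*The same holds with $\beta=0$.*

*Proof.* With $H_h(\zeta)=(4\pi h)^{-1/2}e^{-\zeta^2/4h}$,

$$
E_hf(Z)=\int_0^\infty[H_h(Z-\zeta)\mp H_h(Z+\zeta)]f(\zeta)\,d\zeta .
$$

This is an entire function of $Z$. Write $Z=x+i\vartheta\min(x,r_\tau)$ with $|\vartheta|<\theta$. Move the contour to $\zeta=x'+i\vartheta\min(x',r_s)$, $x'>0$.

For either sign put $d=|x\pm x'|$. Then $|\operatorname{Im}(Z\pm\zeta)|\le\frac14(d+\sqrt h)$, and so $\operatorname{Re}(Z\pm\zeta)^2\ge d^2/2-h$. Hence

$$
e^{\beta(x-x')}\big(|H_h|+\sqrt h|H_h'|\big)(Z\pm\zeta)\le Ch^{-1/2}(1+d/\sqrt h)\,e^{d-d^2/8h}.
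$$

The integral of the right side in $x'$ is bounded uniformly for $h\le1$. ∎

Apply Lemma 5.1 to $\mathbf U'$ with $s=0$ and $\beta=0$. This shows that $|U'|\le C$ on $D_{\theta_1}(\tau)$. Now use (5.1) with $\beta=0$ and integrate along vertical segments. For $\theta\le\theta_1/2$ and $Z\in D_\theta(\tau)$ we obtain

$$
|U'(Z)|\le C,\qquad|\operatorname{Im}U(Z)|+|U'(Z)-U'(x)|\le C\theta. \tag{5.2}
$$

From now on $\theta\le\theta_1/2$.

**Lemma 5.2.** *Let $k=j\alpha$. On $D_\theta(\tau)$,*

$$
|I^+f(Z)|\le Ce^{-\beta x}\min(1,|j|x)\,\|f\|_{\theta,\tau}. \tag{5.3}
$$

*The operators $\mathcal V_k$, $\Pi_k$ and $K_k$ are bounded for $\|\cdot\|_{\theta,\tau}$ by a constant $C_2$ independent of $j$. Moreover, given $J$ and $\varsigma>0$, for all sufficiently small $\theta$,*

$$
\|K_kf\|_{\theta,\tau}\le\varsigma\|f\|_{\theta,\tau}+C_{J,\varsigma}\|f\|_{L^2}\qquad(|j|\le J). \tag{5.4}
$$

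*Proof.* We may assume $j\ne0$. The domain is invariant under translation to the right, so $I^-$ is a contraction. It contains the segment $(0,Z]$, so

$$
|I^+f(Z)|\le\kappa|Z|e^{-\beta x}\|f\|_{\theta,\tau}\int_0^1e^{-(\kappa-\beta)x(1-\sigma)}d\sigma .
$$

Since $\beta\le\kappa/2$ and $|Z|\le2x$, this gives (5.3) and the uniform bounds.

Next, $(I^+f)'=\kappa(f-I^+f)$. Integrating vertically and using (5.2), we get

$$
e^{\beta x}|(U'I^+f)(Z)|\le C_J\theta\|f\|_{\theta,\tau}+e^{\beta x}|U'(x)||I^+f(x)|.
$$

For $x\ge R'$ with $R'$ large, the last term is an arbitrarily small multiple of $\|f\|_{\theta,\tau}$. For $x\le R'$, it is at most $C_{J,R'}\|f\|_{L^2}$ by Cauchy–Schwarz. This proves (5.4). ∎

The transport term $ikU$ has size $|j|$. The next lemma shows that it costs only a small multiple of $|j|$ in the growth rate.

**Lemma 5.3.** *Let $C_1=4C_0$. For sufficiently small $\theta$ and $\rho$, and all $j\in\mathbb Z$,*

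$$
\|G_j(\tau,s)f\|_{\theta,\tau}\le C_1e^{\omega|j|(\tau-s)/4}\|f\|_{\theta,s}.
$$

*Proof.* The case $j=0$ is Lemma 5.1. Let $j\ne0$ and $L_1=4\omega^{-1}\log C_1$. By iteration, it suffices to prove the bound $C_1\|f\|_{\theta,s}$ when $|j|(\tau-s)\le L_1$.

Put $\Phi=k(\tau-s)U$, where $U$ is evaluated at the current time $\tau$. By (5.2), $|\Phi'|\le CL_1$ and $|\operatorname{Im}\Phi|\le CL_1\theta$ on $D_\theta(\tau)$. The heat equation for $U$ gives $\partial_\tau\Phi=kU+\epsilon\Phi''$.

Write $G_j(\tau,s)f=e^{-i\Phi-\epsilon k^2(\tau-s)}g$. The terms containing $\Phi''$ cancel, and the equation becomes

$$
g(\tau)=E_{\epsilon(\tau-s)}f-\epsilon\int_s^\tau E_{\epsilon(\tau-\sigma)}\big(2i\Phi'g'+(\Phi')^2g\big)(\sigma)\,d\sigma, \tag{5.5}
$$

where $E$ is the Dirichlet semigroup. Use the norm

$$
[g]=\sup_{0<|j|(\tau-s)\le L_1}\Big(\|g(\tau)\|_{\theta,\tau}+\sqrt{\epsilon(\tau-s)}\,\|g'(\tau)\|_{\theta,\tau}\Big).
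$$

At time $\sigma$, the expression in parentheses in (5.5) has norm at most $C_{L_1}(\epsilon(\sigma-s))^{-1/2}[g]$. Apply Lemma 5.1 and the identity

$$
\int_s^\tau(\tau-\sigma)^{-1/2}(\sigma-s)^{-1/2}d\sigma=\pi.
$$

They show that the integral operator in (5.5) has norm at most $C_{L_1}\sqrt\epsilon$.

For small $\rho$, equation (5.5) therefore has a solution with $[g]\le2C_0\|f\|_{\theta,s}$. By uniqueness in $L^2$, it represents $G_jf$ on the real axis. Finally, $|e^{-i\Phi}|\le2$ when $\theta$ is small. ∎

**Proposition 5.4.** *There are $\theta_0,\rho,C>0$ such that, for $\theta\le\theta_0$ and all $j\in\mathbb Z$,*

$$
\|S_j(\tau,s)f\|_{\theta,\tau}\le Ce^{\omega\max(2,|j|)(\tau-s)}\|f\|_{\theta,s}. \tag{5.6}
$$

*The solution $\phi$ of Lemma 4.3 satisfies*

$$
\|\phi(\tau)\|_{\theta_0,\tau}\le Ce^{-\lambda(\tau_*-\tau)}\|\phi(\tau_*)\|_{L^2}\qquad(0\le\tau\le\tau_*). \tag{5.7}
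$$

*Proof.* The case $j=0$ is again Lemma 5.1. For $j\ne0$, the function $q(\tau)=S_j(\tau,s)f$ satisfies

$$
q(\tau)=G_j(\tau,s)f-\int_s^\tau G_j(\tau,\sigma)K_kq(\sigma)\,d\sigma .
$$

By Lemmas 5.2 and 5.3, iteration of this formula converges in the complex norms and gives

$$
\|q(\tau)\|_{\theta,\tau}\le C_1e^{(\omega|j|/4+C_1C_2)(\tau-s)}\|f\|_{\theta,s}.
$$

This proves (5.6) for $|j|>J:=1+2C_1C_2/\omega$. Note that $J$ does not depend on $\theta$ or $\rho$.

For $1\le|j|\le J$, use (5.4) with $\varsigma=\omega/(4C_1)$. Gronwall's inequality gives

$$
\|q(\tau)\|_{\theta,\tau}\le Ce^{\omega|j|(\tau-s)/2}\|f\|_{\theta,s}+C\int_s^\tau e^{\omega|j|(\tau-\sigma)/2}\|q(\sigma)\|_{L^2}\,d\sigma. \tag{5.8}
$$

Inserting Lemma 4.2 proves (5.6), because $\max(2,|j|)-|j|/2\ge1$.

For (5.7), use (5.8) with $j=1$ and $s=0$. The form of $\Psi$ gives $\|\phi(0)\|_{\theta_0,0}\le C\le C'\|\phi(0)\|_{L^2}$. Now apply (4.2) to both terms and use $\omega/2<\lambda$. ∎

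## 6. Proof of Theorem C

Fix $\rho$ and $\theta_0$ as above. Set $T_0=\rho$ and $\nu_0=\rho^2$. Let $L\epsilon\le T\le T_0$ and $\tau_*=T/\epsilon$. Let $\mathbf n\in\mathbb Z^2$ be a lattice point nearest to $\xi_*/\epsilon$, and put $\xi=\epsilon\mathbf n=\alpha e$. Then $e^{i\alpha X}=e^{i\mathbf n\cdot\mathbf x}$.

For $q=\sum_jq_j(Z)e^{ij\alpha X}$ put $\|q\|_{\theta,\tau}=\sum_j\|q_j\|_{\theta,\tau}$. Let $\mathcal V$, $\Pi$ and $S$ act mode by mode. They preserve functions that are real for real $X$ and $Z$.

**Step 1: a bilinear estimate.** Suppose that $q$ contains only modes $|j|\le m$, and $\tilde q$ only modes $|j|\le l$, where $m,l\ge1$. For $\tau>0$ and $\theta<\theta'\le\theta_0$,

$$
\|(\mathcal Vq\cdot\nabla)\mathcal V\tilde q\|_{\theta,\tau}\le C\Big(l+\frac m{r_\tau(\theta'-\theta)}\Big)\|q\|_{\theta,\tau}\|\tilde q\|_{\theta',\tau}. \tag{6.1}
$$

The $X$ derivative gives the factor $l$. The $Z$ derivative is multiplied by the second component of $\mathcal Vq$. For that term, combine (5.1), (5.3) and the inequality $\min(1,mx)\le m\min(x,r_\tau)/r_\tau$.

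**Step 2: the series.** Define

$$
q^{(1)}(\tau)=\frac{\operatorname{Re}(e^{i\alpha X}\phi(\tau))}{\|\phi(\tau_*)\|_{L^2}},
$$

where the real part is taken for real $Z$ and then extended holomorphically. For $n\ge2$ define

$$
\mathbf F^{(n)}=\sum_{m+l=n}(\mathcal Vq^{(m)}\cdot\nabla)\mathcal Vq^{(l)},\qquad q^{(n)}(\tau)=-\int_0^\tau S(\tau,s)\Pi\mathbf F^{(n)}(s)\,ds .
$$

Both contain only modes $|j|\le n$. Put

$$
a(\tau)=e^{-\lambda(\tau_*-\tau)},\qquad B(\tau)=\int_0^\tau e^{\omega(\tau-s)}\frac{a(s)}{r_s}\,ds .
$$

We claim that there are constants $b$ and $M$ such that, for $n\ge1$, $0<\theta<\theta_0$ and $\tau\le\tau_*$,

$$
\|q^{(n)}(\tau)\|_{\theta,\tau}\le\frac{b\,a(\tau)}{n^3}\Big(\frac{MB(\tau)}{\theta_0-\theta}\Big)^{n-1}. \tag{6.2}
$$

For $n=1$ this is (5.7), which fixes $b$. Let $n\ge2$, and assume (6.2) for all smaller indices. Put $d=\theta_0-\theta$, and apply (6.1) with $\theta'=\theta+d/(l+1)$. We have

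$$
(\theta_0-\theta')^{-(l-1)}\le3d^{-(l-1)},\qquad \sum_{m+l=n}(ml)^{-2}\le Cn^{-2}.
$$

It follows that

$$
\|\mathbf F^{(n)}(s)\|_{\theta,s}\le\frac{Cb^2M^{n-2}}{n^2d^{\,n-1}}\,\frac{a(s)^2B(s)^{n-2}}{r_s}. \tag{6.3}
$$

By (5.6), the propagator contributes at most $Ce^{n\omega(\tau-s)}$ on these modes. Since $\lambda>\omega$,

$$
e^{n\omega(\tau-s)}a(s)\le a(\tau)e^{(n-1)\omega(\tau-s)}.
$$

Differentiating $(e^{-\omega s}B(s))^{n-1}$ shows that

$$
\int_0^\tau e^{(n-1)\omega(\tau-s)}B(s)^{n-2}\frac{a(s)}{r_s}\,ds=\frac{B(\tau)^{n-1}}{n-1}.
$$

Therefore

$$
\|q^{(n)}(\tau)\|_{\theta,\tau}\le\frac{Cb^2M^{n-2}}{n^3}\,a(\tau)\Big(\frac{B(\tau)}d\Big)^{n-1},
$$

with $C$ independent of $n$ and $M$. Taking $M=Cb$ proves (6.2).

**Step 3: summation.** The function $B$ is increasing, and

$$
B(\tau_*)=\int_0^{\tau_*}e^{-(\lambda-\omega)(\tau_*-s)}\frac{ds}{r_s}\le\frac C{r(T)} .
$$

For $r\equiv1$ this is clear. For $r(t)=\sqrt t$, split the integral at $\tau_*/2$.

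Let $\delta=\delta_0r(T)$, where $\delta_0$ is a small constant. By (6.2),

$$
\|\delta^nq^{(n)}(\tau)\|_{\theta_0/2,\tau}\le b\,\delta\,n^{-3}(C\delta_0)^{n-1}. \tag{6.4}
$$

For $C\delta_0\le1/2$, the series $q=\sum_{n\ge1}\delta^nq^{(n)}$ and its $X$ derivative converge uniformly in this norm.

Put $\mathbf v=\mathcal Vq$. By (5.1), the series for $\mathbf v$ may be differentiated in $Z$ when $Z,\tau>0$. Hence

$$
\mathbf F:=\mathbf v\cdot\nabla\mathbf v=\sum_{n\ge2}\delta^n\mathbf F^{(n)}.
$$

By (6.3), the norm of $\mathbf F(\tau)$ is at most $C/r_\tau$, which is integrable on $(0,\tau_*)$. Summing the Duhamel formulas shows that every mode of $q$ solves (3.3) with this $\mathbf F$.

In particular, $q$ solves a Dirichlet heat equation, periodic in $X$, with source in $L^1_\tau L^2$. So $q$ belongs to $C_\tau L^2\cap L^2_\tau H^1_0$, and the same holds for $\mathbf v$. By Lemma 3.1, $\mathbf v$ is an energy solution of the two-dimensional nonlinear system (3.1).

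By the standard two-dimensional theory, $\mathbf v$ is unique, extends globally, and is smooth for $\tau>0$. Now solve the linear parabolic equation (3.2) with zero initial and boundary values. This gives a global solution $u^\nu$ of (1.1), with no force.

**Step 4: initial and final size.** Only $q^{(1)}$ contributes at $\tau=0$, and $\mathcal V_\alpha(\Psi'+\alpha\Psi)=(\Psi',-i\alpha\Psi)$. So (1.3) holds with

$$
\eta=\frac{\delta}{\|\phi(\tau_*)\|_{L^2}}\le Ce^{-\lambda T/\sqrt\nu}.
$$

The inequality follows from (4.2) at $\tau=0$ and $\|\phi(0)\|_{L^2}\ge c_2$.

At time $\tau_*$, estimate (6.4) gives

$$
w=\delta\,\frac{\operatorname{Re}\big(-ie^{i\mathbf n\cdot\mathbf x}I^+\phi(\tau_*)\big)}{\|\phi(\tau_*)\|_{L^2}}+O(\delta_0\delta)\qquad\text{in }L^\infty .
$$

By (4.3), the average of $|u_3^\nu(T)|$ over $\mathbb T^2\times(0,R\sqrt\nu)$ is at least

$$
\frac{2c_2}{\pi R}\,\delta-C\delta_0\delta\ge\frac{c_2}{\pi R}\,\delta_0\,r(T),
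$$

once $\delta_0$ is fixed small enough. Hölder's inequality now gives (1.4). ∎

## References

1. D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).
2. N. J. Balmforth, P. J. Morrison, *A necessary and sufficient instability condition for inviscid shear flow*, Stud. Appl. Math. 102 (1999).
3. D. Bian, E. Grenier, *Instability of shear layers and Prandtl's boundary layers*, arXiv:2401.15679.
4. P. G. Drazin, L. N. Howard, *The instability to long waves of unbounded parallel inviscid flow*, J. Fluid Mech. 14 (1962).
5. D. Gérard-Varet, Y. Maekawa, N. Masmoudi, *Gevrey stability of Prandtl expansions for 2-dimensional Navier–Stokes flows*, Duke Math. J. 167 (2018).
6. N. Gregory, J. T. Stuart, W. S. Walker, *On the stability of three-dimensional boundary layers with application to the flow due to a rotating disk*, Phil. Trans. Roy. Soc. A 248 (1955).
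7. E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
8. E. Grenier, T. T. Nguyen, *$L^\infty$ instability of Prandtl layers*, Ann. PDE 5 (2019); arXiv:1803.11024.
9. Z. Lin, *Instability of some ideal plane flows*, SIAM J. Math. Anal. 35 (2003).
10. C.-J. Liu, M. Ma, D. Wu, Z. Zhang, *Unstable mode around the 3D boundary layer flow*, arXiv:2509.06089.
11. C.-J. Liu, Y.-G. Wang, T. Yang, *On the ill-posedness of the Prandtl equations in three-dimensional space*, Arch. Ration. Mech. Anal. 220 (2016).
12. M. Sammartino, R. E. Caflisch, *Zero viscosity limit for analytic solutions of the Navier–Stokes equation on a half-space, I and II*, Comm. Math. Phys. 192 (1998).
13. S. Ukai, *A solution formula for the Stokes equation in $\mathbb R^n_+$*, Comm. Pure Appl. Math. 40 (1987).
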